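\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\myparagraph#1{\vspace{4pt}\noindent{\bf #1~~}}
\def\E{\mathbb E}
\def\Var{\operatorname{Var}}
\def\agr{{\tt agr}}
\def\ind{{\tt ind}}
\def\ar{{\tt ar}}
\def\Enc{{\tt Enc}}
\def\polylog{\operatorname{polylog}}
\def\calG{{\cal G}}
\def\calH{{\cal H}}
\def\calP{{\cal P}}
\def\calS{{\cal S}}

\title{\Large\bf Polylogarithmic hardness of approximation for {\sc Sparsest Cut}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best known approximation ratio for the (uniform) {\sc Sparsest Cut} problem is $O(\sqrt{\log n})$ [Arora-Rao-Vazirani, STOC 2004]. Constant ratios were shown to be NP-hard only recently [OpenAI, 2026].

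We prove that a power of $\log n$ is unavoidable. Assuming the Exponential Time Hypothesis, there is an absolute constant $c>0$ such that no polynomial-time algorithm approximates {\sc Sparsest Cut} within a factor of $(\log n)^c$, even on simple unweighted graphs. The same holds for {\sc Minimum Bisection} and for pseudoapproximating {\sc Balanced Separator}. For all three problems the best polynomial-time ratio is therefore $(\log n)^{\Theta(1)}$.

The proof is a deterministic reduction that maps a 3CNF formula of size $N$ to a graph on $2^{O(N^{0.998})}$ vertices with a gap of $N^{\Omega(1)}$. It combines birthday repetition with graphs obtained from hyperplane arrangements.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph on $n$ vertices. The \emph{cost} $E(S,\bar S)$ of a cut $(S,\bar S)$ is the number of edges that cross it, or their total weight if $G$ is weighted. The {\sc Sparsest Cut} problem asks for a cut minimizing the edge expansion $E(S,\bar S)/\min\{|S|,|\bar S|\}$. A cut is \emph{$c'$-balanced} if both sides have at least $c'n$ vertices. {\sc Balanced Separator} asks for a cheapest $\frac13$-balanced cut. A $\lambda$-\emph{pseudoapproximation} for it returns a $c'$-balanced cut, for some constant $c'>0$, that costs at most $\lambda$ times this optimum. {\sc Minimum Bisection} asks for a cheapest cut with $|S|=n/2$.

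Leighton and Rao~\cite{LR} obtained ratio $O(\log n)$ for the first two problems, and Arora, Rao and Vazirani~\cite{ARV} improved it to $O(\sqrt{\log n})$. For {\sc Minimum Bisection}, R\"acke~\cite{Racke} achieved $O(\log n)$. Much later work has made these algorithms faster~\cite{KRV,AK,Sherman,Kolmogorov}. In particular, the algorithm of Sherman~\cite{Sherman} and its simpler parallel version by Kolmogorov~\cite{Kolmogorov} reach ratio $O(\sqrt{(\log n)/\varepsilon})$ with $\tilde O(n^\varepsilon)$ maxflow computations. None of them improves on $\sqrt{\log n}$, and it is natural to ask how much of this factor is inherent.

Lower bounds have been much weaker. Khot~\cite{Khot} and Amb\"uhl, Mastrolilli and Svensson~\cite{AMS} excluded a PTAS for {\sc Minimum Bisection} and {\sc Sparsest Cut} respectively, unless SAT has subexponential randomized algorithms. Raghavendra, Steurer and Tulsiani~\cite{RST} excluded constant ratios under the Small-Set Expansion Hypothesis. A recent manuscript by OpenAI~\cite{OAIhard} proves that every constant ratio is NP-hard for {\sc Sparsest Cut}, and Bonnet~\cite{Bonnet} extended this to {\sc Minimum Bisection}. To our knowledge, no polylogarithmic lower bound was known for any of the three problems.

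\myparagraph{Our contributions}
We prove such a bound. Throughout the paper $c=10^{-7}$.

\begin{theorem}\label{th:main}
Fix $c'\in(0,\frac13]$. There is a deterministic algorithm that, given a 3CNF formula $\varphi$ of sufficiently large size $N$, runs in time $2^{O(N^{0.998})}$ and outputs a simple unweighted graph $G$ on $n$ vertices and a number $\alpha>0$ with the following properties.\\
{\rm (a)} If $\varphi$ is satisfiable then $G$ has a $\frac13$-balanced cut of cost at most $\alpha$.\\
{\rm (b)} Otherwise every $c'$-balanced cut of $G$ has cost at least $\alpha(\log n)^{2c}$.
\end{theorem}

The Exponential Time Hypothesis (ETH) implies that 3SAT on formulas of size $N$ has no $2^{o(N)}$-time algorithm~\cite{IPZ}.

\begin{corollary}\label{cor:main}
Assume ETH. No algorithm with runtime $n^{O((\log n)^{0.001})}$ computes a $(\log n)^c$-approximation for {\sc Sparsest Cut} or {\sc Minimum Bisection}, or a $(\log n)^c$-pseudoapproximation for {\sc Balanced Separator}, even on simple unweighted graphs.
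\end{corollary}

We have not optimized $c$, and we do not come close to the exponent $\frac12$ of the upper bound. Our assumption is stronger than ${\rm P}\ne{\rm NP}$, and the result does not exclude algorithms with larger quasi-polynomial runtimes.

The main difficulty with uniform demands is that every balanced cut must be controlled, including cuts that encode no assignment at all. Our graph discretizes a cube whose dimension is slightly \emph{smaller} than $N$. A satisfying assignment is represented by a piecewise linear function on the cube, and its level sets are cheap cuts. At a typical point the gradient of this function lists some \emph{pieces}, which are small samples from an encoding of the assignment. A piece can occur in the gradient only on a rare event of its own. A cut that depends on this event is thereby committed both to the positions and to the values in the piece. Every cheap balanced cut turns out to supply many pieces that are well spread and mutually compatible, which is impossible if $\varphi$ is unsatisfiable.

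By the birthday paradox, a piece needs only about $\sqrt k$ samples from a string of length $k$. This saving pays for all other overheads of the reduction. It would be lost if we used a single hyperplane arrangement for the whole cube, so we use many arrangements, each involving at most $N^{0.499}$ coordinates.

\myparagraph{Origins of the techniques}
We take from the integrality gap construction of OpenAI~\cite{OAIgap} the idea of covering a cube by several ``charts'' cut out by hyperplanes, so that the smoothed gradient of a cut becomes a combination of permitted normals. Sums of rare predicates are used in~\cite{OAIhard}, with a different soundness argument. We use no theorem from either manuscript.

Birthday repetition is due to Aaronson, Impagliazzo and Moshkovitz~\cite{AIM}. It was applied to {\sc Densest $k$-Subgraph} in~\cite{BKRW,Manurangsi} and combined with short PCPs of proximity in~\cite{Rubinstein}. Our Lemma~\ref{lemma:classes}(b) uses the biclique counting argument of Manurangsi~\cite{Manurangsi}, and Chalermsook et al.~\cite{CCK} subsampled his graph before us. Lemma~\ref{lemma:types} uses the method of Kleitman and Winston~\cite{KW}.

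\myparagraph{Other related work}
For {\sc Sparsest Cut} with arbitrary demands, hardness based on Unique Games goes back to~\cite{CKKRS,KV}. For uniform demands, integrality gaps of the SDP relaxation in~\cite{ARV} were given in~\cite{DKSV,KM}, and~\cite{OAIgap} reaches $\Omega(\sqrt{\log n}/(\log\log n)^3)$. These gaps limit one relaxation, whereas Corollary~\ref{cor:main} applies to all efficient algorithms.

\section{Background: short PCPs and sampling}\label{sec:background}

Logarithms are in base 2, and $N$ is always sufficiently large. A \emph{constraint graph} is a list of constraints, each on two variables over a finite alphabet. We use the following results of Dinur, which build on~\cite{BS}.

\begin{theorem}[\cite{Dinur}]\label{th:Dinur}
There are a constant $\gamma_0>0$, a fixed alphabet $\Sigma\supseteq\{0,1\}$ and polynomial-time algorithms that do the following.\\
{\rm (a)} Given a 3CNF formula $\varphi$ of size $N$, output a bounded-degree constraint graph $H$ over $\Sigma$ of size $N\polylog N$. If $\varphi$ is satisfiable then so is $H$. Otherwise every assignment violates at least a $\gamma_0$ fraction of the constraints.\\
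{\rm (b)} Given a Boolean circuit of size $t$, output a constraint graph over $\Sigma$ of size $t\polylog t$ whose variables include the inputs of the circuit. Every accepted input extends to a satisfying assignment. If a Boolean input has relative distance $\Delta$ from the set of accepted inputs (with $\Delta=1$ if this set is empty), then each of its extensions violates at least a $\gamma_0\Delta$ fraction of the constraints.
\end{theorem}

In (a) we may assume that $H$ has no loops, no isolated vertices and at least $N$ vertices. We also use Spielman's codes~\cite{Spielman}. These are systematic binary codes of constant rate and constant relative distance, with efficiently constructible encoding circuits of linear size.

Two random choices are derandomized by the method of conditional expectations~\cite{Raghavan}, in the following form. A proof is given in Appendix~\ref{sec:sampling}.

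\begin{lemma}\label{lemma:sampling}
Let $\calH$ be a family of rational-valued functions $X\to[0,1]$ on a finite set $X$. Let $\mu_h$ be the average of $h$ over $X$, and let $B=\log(2|\calH|)$. In time polynomial in $t$ and in the size of the tables of these functions, one can find $x_1,\ldots,x_t\in X$ such that
$$\tfrac12t\mu_h-B\;\le\;\sum\nolimits_i h(x_i)\;\le\;2t\mu_h+B\qquad\forall h\in\calH.$$
\end{lemma}

Finally, an arrangement of $R\ge t$ rational hyperplanes in a $t$-dimensional cube has $R^{O(t)}$ faces. These faces, and the volumes of their coordinate projections, can be computed by triangulation in time $R^{O(t)}$ times a polynomial in the bit length.

\section{Our reduction}

\subsection{Block systems}

The reduction passes through the following intermediate problem.

\begin{definition}
A \emph{block system} consists of finite sets $U_1,\ldots,U_M$ (\emph{blocks}) whose elements are called \emph{pieces}, a symmetric \emph{compatibility} relation between pieces of different blocks, and a distribution over $r$-element sets $\pi\subseteq[M]$ (\emph{tests}) that contains each $p\in[M]$ with probability $r/M$. For a test $\pi$ and pieces $a_p\in U_p$, we let $\agr(\pi,a)$ be the largest size of a pairwise compatible subfamily of $(a_p)_{p\in\pi}$.
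\end{definition}

Define
$$\delta=1/\lfloor N^{10^{-5}}\rfloor,\qquad s=\lceil2\log N\rceil+1,\qquad Q=2^{s-1}\in[N^2,2N^2).$$

\begin{theorem}\label{th:system}
Given $\varphi$, one can construct deterministically in time $2^{O(N^{0.998})}$ a block system with
$$\sqrt N\le M\le2\sqrt N,\qquad r=\delta^{-7},\qquad Q\le|U_p|\le2^{N^{0.496}}$$
and at most $2^{N^{0.001}}$ tests, such that the following holds.\\
{\rm (a)} If $\varphi$ is satisfiable then there are sets $\sigma_p\subseteq U_p$ of size $Q$ such that any two pieces from different sets $\sigma_p$ are compatible.\\
{\rm (b)} Suppose $\varphi$ is unsatisfiable. Let $a_p\in U_p$ be independent random pieces with $\Pr[a_p=a]\le2/Q$ for all $p$ and $a$, and let $\pi$ be an independent random test. Then $\Pr[\agr(\pi,a)>3\delta r]\le e^{-1/\delta}$.
\end{theorem}

We prove this theorem in Section~\ref{sec:system}. Two of its features matter here: both $\sum_p\log|U_p|$ and $(r\log|U_p|)^2$ are polynomially smaller than $N$, and $Q$ is only polynomial in $N$.

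\subsection{The graph}\label{sec:graph}

We first construct a weighted graph $G_0$. Set
$$L=\lceil N^{2c}\rceil,\qquad \rho=L^{-4},\qquad T=L^6,\qquad\eta=L^{-12},\qquad \beta=N^{-2},\qquad q=N^{10},$$
$$J=\lceil N^{0.497}\rceil,\qquad m=MsJ,\qquad d=\lceil T\sqrt m\log^2N\rceil .$$
Then $3\delta\le\eta^3$, $m=N^{0.997+o(1)}$ and $2d\le N^{0.499}\le M$.

Choose vectors $u_a\in\{\pm1\}^J$, one for each piece $a$, so that
\begin{equation}\label{eq:code}
|\langle u_a,u_{a'}\rangle|\le\tfrac12\eta^2J\qquad\text{for distinct $a,a'$ in the same block.}
\end{equation}
A random vector violates~\eqref{eq:code} against a fixed one with probability at most $2e^{-\eta^4J/8}<1/|U_p|$. So the vectors can be chosen greedily in time $2^{O(J)}$.

Let $\Omega=[-1,1]^m$ with the uniform probability measure. We write a point as $y=(y_p)_{p\in[M]}$, where $y_p=(y_{p,1},\ldots,y_{p,s})$ and $y_{p,j}\in[-1,1]^J$. A piece $a\in U_p$ is \emph{present} at $y$ if $\langle u_a,y_{p,j}\rangle>0$ for all $j\in[s]$. This event has probability $2^{-s}$.

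\myparagraph{Grid vertices}
Divide $\Omega$ into cubes of side $1/q$. Each cube is a vertex of $G_0$. We identify the cube containing $y$ with its lowest corner $\lfloor y\rfloor$.

\myparagraph{Charts}
We use two distributions over sets of coordinates $P\subseteq[m]$.
\begin{itemize}
\item Under $\calP_1$, each block independently contributes one uniformly random coordinate with probability $d/M$, and nothing otherwise.
\item Under $\calP_2$, the set $P$ consists of all coordinates of the blocks in a random test.
\end{itemize}
We build a \emph{chart} for each set $P$ of size at most $N^{0.499}$ in the support of either distribution, and write $\Pr[P]$ for its probability. This covers all of $\calP_2$, and all but an $e^{-\Omega(d)}$ fraction of $\calP_1$.

To build the chart, cut $\Omega$ by all hyperplanes
\begin{equation}\label{eq:hyperplanes}
\langle b,y\rangle=t,\qquad\text{where $b\in\{0,\pm1\}^m$ is nonzero and supported on $P$, and $t\in\tfrac1{2q}\mathbb Z$,}
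\end{equation}
and by the grid hyperplanes of the coordinates outside $P$. Each resulting \emph{cell} lies in one grid cube and is a new vertex of $G_0$.

A \emph{wall} is a common facet of two cells that lies on a hyperplane~\eqref{eq:hyperplanes}. Its normal $b_\Phi\in\{0,\pm1\}^m$ is unique up to sign. We measure a wall $\Phi$ by
$$\ar(\Phi)=\frac{\operatorname{area}(\Phi)}{2^m\|b_\Phi\|_2}.$$

In charts from $\calP_1$ all walls are \emph{legal}. In the chart of a test $\pi$, a wall is legal if $b_\Phi$ or $-b_\Phi$ has the following form. In each block $p\in\pi$ it is either zero, or it equals $u_{a_p}$ on one sub-block $y_{p,j}$ and zero on the others. The pieces $a_p\in U_p$ that occur must be pairwise compatible and present on the wall. Presence is constant on the relative interior of a wall, because the hyperplanes defining it are among~\eqref{eq:hyperplanes}.

\myparagraph{Edges}
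Let $y,z\in\Omega$ be independent and uniform. Let $y'$ be obtained from $y$ by resampling each block independently with probability $\rho$, and let $Y=(1-\beta)y+\beta z$. There are four kinds of edges, and the weights of parallel edges are added.
\begin{itemize}
\item[(E1)] Grid vertices $v,v'$ are joined with weight $L^2\Pr[\lfloor y\rfloor=v,\lfloor y'\rfloor=v']$.
\item[(E2)] Grid vertices $v,v'$ are joined with weight $L^2\Pr[\lfloor y\rfloor=v,\lfloor Y\rfloor=v']$.
\item[(E3)] A cell $C$ of chart $P$ is joined to its grid cube with weight $N^7\Pr[P]\Pr[y\in C]$.
\item[(E4)] The two cells at a wall $\Phi$ of chart $P$ are joined with weight $\lceil\sqrt m\rceil\Pr[P]\,\ar(\Phi)$ if $\Phi$ is legal, and with infinite weight otherwise.
\end{itemize}

There are $2^{O(m\log N)}$ grid vertices and $2^{O(N^{0.499}\log N)}$ charts. A chart is the product of a grid with an arrangement of $O(3^{|P|}qm)$ hyperplanes in dimension $|P|\le N^{0.499}$. Hence $G_0$ has $2^{O(N^{0.998})}$ vertices and can be constructed in time $2^{O(N^{0.998})}$.

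\subsection{Completeness}

\begin{lemma}\label{lemma:completeness}
If $\varphi$ is satisfiable then $G_0$ has a cut of cost at most $\log^3N$ with at least $40\%$ of the grid vertices on each side.
\end{lemma}

\begin{proof}
Take the sets $\sigma_p$ from Theorem~\ref{th:system}(a) and define
$$f(y)=\sum_p g_p(y_p),\qquad g_p(y_p)=\max\Big\{0,\ \max_{a\in\sigma_p}\min_{j\in[s]}\langle u_a,y_{p,j}\rangle\Big\}.$$
Break ties by a fixed order. Then $f(y)=\langle b(y),y\rangle$, where $b(y)$ is zero on block $p$ if $g_p=0$, and otherwise consists of $u_a$ on sub-block $j$ for the pair $(a,j)$ that attains $g_p$. The pieces occurring in $b(y)$ are present at $y$ and pairwise compatible. The function $f$ is 1-Lipschitz in the $\ell_1$ norm.

\myparagraph{Distribution of $f$}
Let $t_0=\sqrt J/s^2$. By the Berry--Esseen theorem, $\Pr[\langle u_a,y_{p,j}\rangle\ge t_0]=\frac12-O(s^{-2})$.

For $a\ne a'$, write the two inner products as $A+A'$ and $A-A'$, where $A$ and $A'$ sum over the coordinates on which $u_a,u_{a'}$ agree and disagree. The variables $A,A'$ are independent, and by~\eqref{eq:code} their variances have ratio $1+O(\eta^2)$. So both inner products are positive with probability $\Pr[A>|A'|]=\frac14+O(\eta^2+J^{-1/2})$.

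The $s$ sub-blocks are independent and $Q=2^{s-1}$. The union bound and inclusion-exclusion therefore give
$$\Pr[g_p>0]\le\tfrac12,\qquad\Pr[g_p\ge t_0]\ge\tfrac12-\tfrac18-o(1)\ge\tfrac13 .$$
Thus $\Var g_p\ge t_0^2/6$, and the standard deviation $\Delta$ of $f$ satisfies $\Delta=\Omega(\sqrt m/s^{2.5})$. Also $0\le g_p\le\max_{a\in\sigma_p}|\langle u_a,y_{p,1}\rangle|$, so $\E g_p^3=O((Js)^{3/2})$. Since $M\ge\sqrt N$, the Berry--Esseen theorem shows that $(f-\E f)/\Delta$ is $o(1)$-close to a standard Gaussian in Kolmogorov distance.

\myparagraph{The cut}
Let $\Theta$ be the set of $\theta\in\frac1q(\mathbb Z+\frac12)$ with $|\theta-\E f|\le\Delta/10$. Note that $|\Theta|\ge q\Delta/10$. Let $y^P$ denote the point $y$ with its coordinates outside $P$ rounded down to the grid.

For $\theta\in\Theta$, color a grid vertex $v$ by the indicator of $f(v)>\theta$. Color a cell of chart $P$ by the indicator of $f(y^P)>\theta$, for $y$ in its interior. Each color takes at least $40\%$ of the grid vertices, since $|f(y)-f(\lfloor y\rfloor)|\le m/q$.

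Suppose that $f(y^P)=\theta$. The rounded coordinates contribute a multiple of $1/q$ to $f(y^P)$, while $\theta$ is not such a multiple. So $y$ lies on a hyperplane~\eqref{eq:hyperplanes} whose normal is the restriction of $b(y^P)$ to $P$. By continuity, the color of a cell is well defined. If a wall $\Phi$ is cut then $f(y^P)=\theta$ on $\Phi$. A relative interior point of $\Phi$ lies on only one of the hyperplanes, so there the restriction of $b(y^P)$ to $P$ equals $\pm b_\Phi$. In particular, only legal walls are cut.

\myparagraph{The cost}
Choose $\theta\in\Theta$ uniformly. It separates two numbers at distance $x$ with probability at most $10(x+1/q)/\Delta$. We have $\E(f(y)-f(y'))^2=2\rho\Delta^2$, so the edges (E1) have expected cost $O(L^2\sqrt\rho)=O(1)$. The bounds $\|y-Y\|_1\le2\beta m$ and $\|y^P-\lfloor y\rfloor\|_1\le m/q$ show that the edges (E2) and (E3) have expected cost $o(1)$.

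For (E4), fix a chart $P$. We claim that
\begin{equation}\label{eq:walls}
\sum_{\theta\in\Theta}\ \sum_{\Phi\text{ cut by }\theta}\ar(\Phi)\le2q .
\end{equation}
Assign each wall to the first coordinate $i$ with $(b_\Phi)_i\ne0$. Then $2\,\ar(\Phi)$ is the probability that a random line parallel to the $i$-th axis meets $\Phi$.

Along such a line, $b(y^P)$ is determined by the order of $Qs+1$ affine functions. So the line splits into at most $3(Qs+1)^2$ intervals or points on which $b(y^P)$ is constant. Cut walls assigned to $i$ are met only in those intervals where $i$ is the first coordinate of $P$ on which $b(y^P)$ is nonzero. There $f$ has slope $\pm1$, so an interval of length $x$ contains at most $qx+1$ points with $f\in\Theta$. The expected total length of these intervals, summed over $i\in P$, is at most 2. Hence the left-hand side of~\eqref{eq:walls} is at most $q+2m(Qs+1)^2\le2q$.

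By~\eqref{eq:walls}, the edges (E4) have expected cost $O(\sqrt m/\Delta)=O(s^{2.5})$. So some $\theta$ gives total cost at most $\log^3N$.
\end{proof}

\subsection{Soundness}

\begin{lemma}\label{lemma:soundness}
If $\varphi$ is unsatisfiable then every cut of $G_0$ with at least a $c'/2$ fraction of the grid vertices on each side has cost more than $L$.
\end{lemma}

Suppose that such a cut has cost at most $L$. It then cuts no illegal wall. Let $S:\Omega\to\{0,1\}$ be the coloring that it induces through the grid vertices, and let $S_P$ be the coloring induced through the cells of chart $P$. Let $B_y=(1-\beta)y+\beta\Omega\subseteq\Omega$, and let $F(y)$ and $F_P(y)$ be the averages of $S$ and $S_P$ over the box $B_y$. These functions are Lipschitz, with partial derivatives bounded by $1/\beta$.

We will find a vector field $Z$ that correlates with $\nabla F$, and then use the charts to show that it cannot.

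Let $I\subseteq[M]$ contain each block independently with probability $\rho$, and denote $\xi=(I,(y_p)_{p\notin I})$.

\begin{lemma}\label{lemma:field}
There is a vector $Z=(Z_p)_{p\in[M]}\in\mathbb R^m$, depending on $I$ and $y$, with the following properties.\\
{\rm (a)} $Z_p=0$ for $p\notin I$, and $Z_p$ is a function of $\xi$ and $y_p$ for $p\in I$.\\
{\rm (b)} $\|Z\|_\infty\le2$ and $\E[\|Z\|_2^2\mid\xi]\le1$.\\
{\rm (c)} $\E\langle\nabla F(y),Z\rangle=\Omega(\rho)$.
\end{lemma}

\begin{proof}
The edges (E1) and (E2) give $\Pr[S(y)\ne S(y')]\le1/L$ and $\E|S-F|\le1/L$. Since $\Var S=\Omega(1)$, we get $\Var F=\Omega(1)$ and $\E(F(y)-F(y'))^2\le3/L$.

Let $F=\sum_{A\subseteq[M]}F^A$ be the Efron--Stein decomposition over blocks. Then
$$3/L\;\ge\;2\sum_A\big(1-(1-\rho)^{|A|}\big)\|F^A\|_2^2\;\ge\sum_{|A|>1/\rho}\|F^A\|_2^2 .$$
So the sets with $1\le|A|\le1/\rho$ have total weight $\Omega(1)$. Each of them satisfies $\Pr[|A\cap I|=1]\ge\rho/e$. For $p\in I$ define
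$$h_p=\E[F\mid\xi,y_p]-\E[F\mid\xi]=\sum_{A\cap I=\{p\}}F^A .$$
It follows that
$$\E\sum_{p\in I}Fh_p=\E\sum_{p\in I}h_p^2=\Omega(\rho),\qquad\sum_{p\in I}\E[h_p^2\mid\xi]\le\Var(F\mid\xi)\le\tfrac14 .$$

Fix $\xi$ and $p\in I$, and let $x_1,\ldots,x_{sJ}$ be the coordinates of $y_p$. Write $h_p=\sum_iD_i(x_1,\ldots,x_i)$ as a sum of martingale differences, so that $|D_i|\le1$. Define the components of $Z_p$ by
$$(Z_p)_i=\int_{x_i}^1D_i(x_1,\ldots,x_{i-1},t)\,dt .$$
This function vanishes at $x_i=\pm1$, and its derivative in $x_i$ is $-D_i$. Integration by parts gives $\E[FD_i\mid\xi]=\E[\partial_iF\cdot(Z_p)_i\mid\xi]$, which proves (c). Also $|(Z_p)_i|\le2$ and $\E[(Z_p)_i^2\mid\xi]\le4\E[D_i^2\mid\xi]$, which proves (b).
\end{proof}

We say that a wall is \emph{near} $y$ if its intersection with $B_y$ has positive area.

\begin{lemma}\label{lemma:transfer}
Draw $P$ from $\calP_1$ or $\calP_2$ independently of $(I,y)$, and let $\lambda$ be the probability that $P$ contains a given coordinate. Let $W\in[-2,2]^m$ be a function of $(I,y)$, and let $h\ge0$. Suppose that with probability $1-N^{-\omega(1)}$ the set $P$ has a chart, and every cut wall $\Phi$ of this chart near $y$ satisfies $|\langle b_\Phi,W\rangle|\le h$. Then
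$$\E\langle\nabla F(y),W\rangle\le\frac{2Lh}{\lambda\sqrt m}+\frac1N .$$
\end{lemma}

\begin{proof}
Let $\nabla_P$ denote the gradient in the coordinates of $P$. Then $\E\langle\nabla F,W\rangle=\lambda^{-1}\E\langle\nabla_PF,W\rangle$, and $\lambda\ge1/N$. Since $|\langle\nabla_PF,W\rangle|\le2m/\beta$, the exceptional event contributes $N^{-\omega(1)}$.

Outside this event we replace $F$ by $F_P$. The derivative $\partial_i(F-F_P)$ is $\frac{1-\beta}{2\beta}$ times the difference between the averages of $S-S_P$ over two opposite faces of $B_y$. For random $y$, a random point of such a face has density at most $(1-\beta)^{-m}\le2$. Hence $\E|\partial_i(F-F_P)|\le\frac2\beta\Pr[S\ne S_P]$. By (E3), $\sum_P\Pr[P]\Pr[S\ne S_P]\le LN^{-7}$. So the replacement changes the result by at most $N\cdot2m\cdot\frac2\beta\cdot LN^{-7}=o(1/N)$.

In the directions of $P$, the function $S_P$ jumps only across cut walls. By the divergence theorem, for almost all $y$,
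$$\nabla_PF_P(y)=(1-\beta)\beta^{-m}\sum_{\Phi\text{ cut}}\pm\,\ar(\Phi\cap B_y)\,b_\Phi ,$$
where $\ar(\Phi\cap B_y)$ has the same normalization as $\ar(\Phi)$. Outside the exceptional event this gives $\langle\nabla_PF_P,W\rangle\le h\beta^{-m}\sum_{\Phi\text{ cut}}\ar(\Phi\cap B_y)$. A fixed point lies in $B_y$ with probability at most $2\beta^m$. So the expectation of this bound over $y$ is at most $2h\sum_{\Phi\text{ cut}}\ar(\Phi)$. By (E4), the last sum is at most $L/\sqrt m$ on average over $P$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:soundness}]
Write $Z=Z'+Z''$, where $Z'$ keeps the blocks with $\|Z_p\|_2>T/\sqrt M$ and $Z''$ keeps the others. Given $\xi$, the blocks of each of these vectors are independent.

\myparagraph{Large blocks}
By Lemma~\ref{lemma:field}(b),
$$\E[\|Z'\|_1\mid\xi]\le\sqrt{sJ}\sum_p\E[\|Z'_p\|_2\mid\xi]\le\sqrt{sJ}\cdot\frac{\sqrt M}T=\frac{\sqrt m}T .$$
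Draw $P$ from $\calP_1$, so that $\lambda=d/m$. Given $\xi$, the quantity $\sum_{i\in P}|Z'_i|$ is a sum of $M$ independent variables in $[0,2]$. Its mean is at most $d/(T\sqrt m)\le2\log^2N$. By the Chernoff bound it is at most $h=4\log^2N$ with probability $1-N^{-\omega(1)}$. This quantity bounds $|\langle b_\Phi,Z'\rangle|$ for all walls of the chart, so Lemma~\ref{lemma:transfer} gives
\begin{equation}\label{eq:large}
\E\langle\nabla F,Z'\rangle\le8L/T+1/N .
\end{equation}

\myparagraph{Small blocks}
Let $\Gamma=T\sqrt{J/M}$. Then $|\langle u_a,Z''_{p,j}\rangle|\le\Gamma$ for all $a\in U_p$ and $j\in[s]$. Call the pair $(a,j)$ \emph{heavy} if $|\langle u_a,Z''_{p,j}\rangle|>\eta\Gamma$.

Suppose that a block has $t>0$ heavy pairs. Place each vector $u_a/\sqrt J$ on its sub-block $j$, with the sign that makes its inner product with $Z''_p$ positive, and add these vectors. By Cauchy--Schwarz and~\eqref{eq:code} we get $t\eta<\sqrt{t+t^2\eta^2/2}$. Hence $t<2/\eta^2$.

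Call $a\in U_p$ a \emph{candidate} if it belongs to a heavy pair and $\langle u_a,y_{p,j}\rangle\ge-2\beta J$ for all $j\in[s]$. The second condition holds whenever $a$ is present at some point of $B_y$. Its probability over $y_p$ is at most $(\frac12+\beta J)^s\le1/Q$.

For $i\le2/\eta^2$, let $a_p^i$ be the $i$-th candidate of block $p$ in a fixed order. If there are fewer than $i$ candidates, let $a_p^i$ be an independent uniformly random piece of $U_p$. Blocks outside $I$ have no candidates. So for fixed $i$ and $\xi$, the pieces $a^i_p$ are independent and take each value with probability at most $2/Q$. By Theorem~\ref{th:system}(b), with probability $1-N^{-\omega(1)}$ a random test $\pi$ satisfies $\agr(\pi,a^i)\le3\delta r$ for all $i$.

Assume this event, and let $\Phi$ be a legal wall near $y$ in the chart of $\pi$. The pieces in $b_\Phi$ are pairwise compatible, and those that occur in heavy pairs are candidates. Therefore $b_\Phi$ contains at most $(2/\eta^2)\cdot3\delta r\le2\eta r$ heavy pairs, and $|\langle b_\Phi,Z''\rangle|\le3\eta r\Gamma$. Lemma~\ref{lemma:transfer} for $\calP_2$, with $\lambda=r/M$, gives
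\begin{equation}\label{eq:small}
\E\langle\nabla F,Z''\rangle\le6L\eta T\sqrt{MJ/m}+1/N\le6L\eta T+1/N .
\end{equation}

Adding~\eqref{eq:large} and~\eqref{eq:small} yields $\E\langle\nabla F,Z\rangle=O(L^{-5})$. This contradicts Lemma~\ref{lemma:field}(c), since $\rho=L^{-4}$.
\end{proof}

\subsection{Final reduction}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $n_0$ be the number of vertices of $G_0$. Replace every grid vertex by a clique of size $n_0^5$ and every other vertex by a clique of size $n_0^4$. Replace an edge of weight $x$ by a matching of $\lceil n_0^2\min\{x,L\}\rceil$ edges between the two cliques. The resulting graph $G$ is simple and has $n\le n_0^6$ vertices. All but an $o(1)$ fraction of them come from grid vertices.

Set $\alpha=n_0^2(\log^3N+1)$. Part (a) follows from Lemma~\ref{lemma:completeness}.

For (b), consider a $c'$-balanced cut of cost less than $Ln_0^2$. It splits no clique and cuts no edge of original weight at least $L$. So it defines a cut of $G_0$ of cost less than $L$, with at least a $c'/2$ fraction of the grid vertices on each side. This contradicts Lemma~\ref{lemma:soundness}. Finally, $Ln_0^2\ge\alpha(\log n)^{2c}$ because $\log n=O(N^{0.998})$.
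\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
On the graphs of Theorem~\ref{th:main}, the stated runtime is $2^{O(N^{0.999})}$. It remains to show that each of the algorithms would distinguish cases (a) and (b). For {\sc Balanced Separator} this is immediate.

For {\sc Minimum Bisection}, add between $n/3$ and $n/3+2$ isolated vertices so that the total is even. Every $\frac13$-balanced cut of $G$ extends to a bisection, and every bisection restricts to a $\frac14$-balanced cut of $G$. Apply Theorem~\ref{th:main} with $c'=\frac14$.

For {\sc Sparsest Cut} we use the standard argument of~\cite{LR}. Start with $R=\varnothing$. While $|R|<n/10$, run the $\lambda$-approximation algorithm on $G-R$ and add the smaller side of its cut to $R$. At the end $n/10\le|R|\le3n/5$. In case (a) each graph $G-R$ that we process has edge expansion at most $5\alpha/n$, so the final cut has cost at most $5\lambda\alpha|R|/n\le3\lambda\alpha$. Apply Theorem~\ref{th:main} with $c'=\frac1{10}$.
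\end{proof}

\section{Proof of Theorem~\ref{th:system}}\label{sec:system}

From the previous section we keep only the notation of Theorem~\ref{th:system}. Set
$$\delta_0=\delta^4,\qquad D=\delta^{-8},\qquad r_0=\delta^{-2},$$
and let $\mathbb F$ be a field whose size $w\in[N^{0.01},2N^{0.01})$ is a power of two.

\subsection{Lines and types}

Let $H$ be the constraint graph of Theorem~\ref{th:Dinur}(a), and let $N_1$ be its number of vertices. We need a map $\psi:V(H)\to\mathbb F^2$ with two properties:
\begin{itemize}
\item[(i)] each point has at most $2N_1/w^2$ preimages;
\item[(ii)] for a random edge $(u,v)$, the pair $(\psi(u),\psi(v))$ is $o(1)$-close to uniform in total variation.
\end{itemize}
For a 4-wise independent random map, (i) fails with probability at most $w^4/N_1$ by Chebyshev's inequality. Since degrees are bounded, the number of edges mapped to a given pair of points has variance $O(N_1/w^4)$. So the expected distance in (ii) is $O(w^2/\sqrt{N_1})$. We can thus find $\psi$ by searching a 4-wise independent family of polynomial size.

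By a \emph{line} we mean one of the $w^2$ non-vertical lines in $\mathbb F^2$. A \emph{value} for a line $e$ is an assignment to $\psi^{-1}(e)$. We write it as a string of $b=\Theta(N_1/w)$ bits. Values $x_e,x_{e'}$ for distinct lines \emph{conflict} if some edge of $H$ is violated when one endpoint is assigned by $x_e$ and the other by $x_{e'}$. A \emph{table} $x$ specifies a value for each line. Let $\Gamma_x$ be the graph on the lines whose edges are the conflicts of $x$.

Call a graph on the lines \emph{locally dense} if every set $\calS$ of at least $\delta_0w^2$ lines contains a line with at least $\gamma_0|\calS|/2$ neighbors in $\calS$.

\begin{lemma}\label{lemma:lines}
If $\varphi$ is unsatisfiable then $\Gamma_x$ is locally dense for every table $x$.
\end{lemma}

\begin{proof}
Let $\nu$ be the distribution of a random point on a random line of $\calS$. Distinct lines share at most one point, so $\nu$ has collision probability at most $w^{-2}+1/(|\calS|w)$. Its total variation distance from uniform is therefore at most $(\delta_0w)^{-1/2}=o(1)$.

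For each point $g$ in the support of $\nu$, independently choose a random line $e(g)\in\calS$ through $g$, and assign $\psi^{-1}(g)$ according to $x_{e(g)}$. Assign the other vertices arbitrarily. At least a $\gamma_0$ fraction of the edges are violated. By (ii), for $(g,g')\sim\nu\times\nu$ there is a violated edge between $\psi^{-1}(g)$ and $\psi^{-1}(g')$ with probability at least $\gamma_0-o(1)$.

The pair $(e(g),e(g'))$ is $o(1)$-close to uniform on $\calS\times\calS$, and its two lines are distinct with probability $1-o(1)$. So $\calS$ has average degree at least $(\gamma_0-o(1))|\calS|$ in $\Gamma_x$.
\end{proof}

Consider a $D$-tuple $p$ of lines. We refer to its $D$ entries as \emph{slots}. For a graph $\Gamma$ on the lines, let $\ind_\Gamma(p)$ be the largest fraction of slots whose lines span no edge of $\Gamma$.

\begin{lemma}\label{lemma:types}
In time $2^{O(N^{0.05})}$ one can construct a list of $w^5$ such tuples over which $\ind_\Gamma$ has average at most $13\delta_0$, for every locally dense $\Gamma$.
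\end{lemma}

\begin{proof}
Fix $\Gamma$. Given a set of lines $A$, run the following procedure, starting with $\calS$ equal to the set of all lines. While $|\calS|\ge\delta_0w^2$, take the first line $e$ of maximum degree in $\Gamma[\calS]$ and delete it from $\calS$. If $e\in A$, also record $e$ and delete its neighbors.

At most $f=O(\log(1/\delta))$ lines are recorded, and they determine the whole run. The recorded lines together with the final $\calS$ form a \emph{container} of at most $2\delta_0w^2$ lines. If $A$ is independent then it lies in its container.

Now let $p$ be a uniformly random tuple. There are at most $(D+1)^f$ ways to choose the slots that hold the recorded lines. Given the lines in these slots, every other slot falls in the container independently with probability at most $2\delta_0$. By the Chernoff bound,
$$\Pr[\ind_\Gamma(p)>5\delta_0]\le(D+1)^fe^{-\Omega(\delta_0D)}\le\delta_0 .$$
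Hence $\E\,\ind_\Gamma(p)\le6\delta_0$. Apply Lemma~\ref{lemma:sampling} with $t=w^5$ to the at most $2^{w^4}$ functions $\ind_\Gamma$.
\end{proof}

The entries of this list are called \emph{types}. A \emph{label} for a type assigns values to its lines so that no two of them conflict. Lemmas~\ref{lemma:lines} and~\ref{lemma:types} give the following statement.
\begin{itemize}
\item[$(\ast)$] \emph{Suppose $\varphi$ is unsatisfiable. Fix a table and a label for each of some of the types. Then for a random type and a random slot, the probability that the type has a label which agrees with the table at this slot is at most $13\delta_0$.}
\end{itemize}

\subsection{Literals and pieces}

Let $\Enc$ be Spielman's code for messages of $b$ bits, and let $3\zeta=\Omega(b)$ be its distance. For each line $e$ introduce Boolean \emph{input variables}, meant to hold $\Enc(x_e)$. They are shared by all types that contain $e$.

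For each type, a circuit of size $O(D^2b)$ checks that the input variables of its lines encode a label. Apply Theorem~\ref{th:Dinur}(b) to this circuit, using new auxiliary variables for each type. By repeating all constraints equally often, we may assume that there are at least as many constraints as inputs.

A type has one \emph{position} for each of its constraints and one for each of its input variables. A \emph{literal} at a position is a satisfying assignment of the constraint, or a value of the input variable. Literals always give Boolean values to input variables. We add dummy positions, each with a single empty literal, so that all types have the same number $k\le D^2b\polylog N$ of positions.

Each position has fewer than $K=|\Sigma|^2+1$ literals. If some position has none then $\varphi$ is unsatisfiable, and we output any system of the required size with no compatible pairs. We assume from now on that this does not happen.

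Two literals \emph{clash} if they give different values to some variable. In particular, distinct literals at the same position clash. Define
$$\gamma=D^{-3},\qquad u=D\sqrt k,\qquad\ell=\lceil D^8\sqrt k\rceil,\qquad\beta=\delta^{10},$$
and note that $\gamma k=o(b)$. A \emph{piece} of type $p$ is a sequence of $\ell$ literals of type $p$. Let $X_p$ be the set of these pieces, and let $X=\bigcup_pX_p$. Since $k\le D^3N^{0.99}$, we have
$$\log|X|\le D^{11}N^{0.495}\le N^{0.4959}.$$
Two pieces are \emph{compatible} if no literal of one clashes with a literal of the other.

The \emph{base system} has a block $(i,j,p)$ for all $i,j\in[r_0]$ and every type $p$. For now this block consists of all of $X_p$. To sample a test, let $e$ be the line in a random slot of a random type. Then, independently for each $i\in[r_0]$, draw a uniformly random pair (type, slot) among those that hold $e$, and let $p_i$ be its type. The test is
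$$\pi=\{(i,j,p_i)\;:\;i,j\in[r_0]\}.$$
Each of the drawn pairs is marginally uniform. We call the blocks of $\pi$ with the same $i$ a \emph{row}.

\subsection{Large families of pieces}

Call a family of pieces of one type \emph{large} if it has exactly $\lfloor k^\ell/20\rfloor$ members.

A \emph{class} is a pair $(\calG,A)$, where $A$ is a set of literals of one type and $\varnothing\ne\calG\subseteq A^\ell$, that has two properties:
\begin{itemize}
\item $|A|\ge(1-\gamma)k$;
\item $|\calG\cap B^\ell|<e^{-u}|\calG|$ for all $B\subseteq A$ with $|A\setminus B|\ge\gamma k$.
\end{itemize}
Two classes are \emph{friendly} if independent random pieces from them are compatible with probability at least $\beta$. A class is \emph{decodable} if $A$ contains all but at most $\zeta$ of the input literals in the encoding of some label. For each decodable class we fix one such label.

\begin{lemma}\label{lemma:classes}
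{\rm (a)} All but a $\beta$ fraction of a large family can be partitioned into classes.\\
{\rm (b)} If $(\calG,A)$ and $(\calG',A')$ are friendly, then one can delete at most $\gamma k$ literals from each of $A,A'$ so that no clash between the two sets remains.\\
{\rm (c)} If two friendly classes are decodable, then their labels agree on every common line.\\
{\rm (d)} If $K$ classes of the same type are pairwise friendly, then all of them are decodable.
\end{lemma}

\begin{proof}
\myparagraph{(a)}
Suppose that more than a $\beta$ fraction of the family remains. Let $\calG$ be the remainder, and let $A$ be the set of all literals of the type. While some $B$ violates the second property, replace $(\calG,A)$ by $(\calG\cap B^\ell,B)$. This happens at most $K/\gamma$ times, so in the end
$$|A|^\ell\ge|\calG|\ge\beta\lfloor k^\ell/20\rfloor e^{-uK/\gamma}.$$
It follows that $|A|\ge k\exp(-2KD^{-4})\ge(1-\gamma)k$. Remove this class and repeat.

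\myparagraph{(b)}
Sample $t=\lceil\sqrt k\rceil$ pieces from each class. By two applications of Jensen's inequality, all $t^2$ pairs are compatible with probability at least $\beta^{t^2}$. In that case the literals of the two samples form sets $B\subseteq A$ and $B'\subseteq A'$ with no clash between them.

There are at most $4^{Kk}$ such pairs of sets, so one of them satisfies
$$\frac{|\calG\cap B^\ell|}{|\calG|}\cdot\frac{|\calG'\cap B'^\ell|}{|\calG'|}\;\ge\;\beta^t\,4^{-Kk/t}\;\ge\;e^{-u}.$$
Both factors are then at least $e^{-u}$. Hence $|A\setminus B|<\gamma k$ and $|A'\setminus B'|<\gamma k$.

\myparagraph{(c)}
By (b), the two codewords of a common line differ in at most $2\zeta+2\gamma k<3\zeta$ places. So they are equal.

\myparagraph{(d)}
By (b), the literal sets $A_1,\ldots,A_K$ have subsets $B_1,\ldots,B_K$ of size at least $(1-K\gamma)k$, with no clashes between different subsets. Call a position \emph{unanimous} if every $B_i$ has a literal there.

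If two of the sets have literals at a position, then all literals that the sets have there coincide. If only one set does, it has at most $K-1$ of them. So a unanimous position contributes $K$ to $\sum_i|B_i|$, and any other position contributes at most $K-1$. Since $\sum_i|B_i|\ge Kk-K^2\gamma k$, at most $K^2\gamma k$ positions are not unanimous.

The literals at unanimous positions lie in both $B_1$ and $B_2$, so they do not clash with each other. Extend them to an assignment of all variables, with Boolean inputs. It violates at most $K^2\gamma k$ constraints. By Theorem~\ref{th:Dinur}(b), its input part is within Hamming distance $K^2\gamma k/\gamma_0$ of the encoding of a label. Each $A_i$ therefore misses only $O(\gamma k)\le\zeta$ input literals of this encoding.
\end{proof}

\begin{lemma}\label{lemma:large}
Suppose $\varphi$ is unsatisfiable, and each block of the base system independently draws a uniformly random piece from a large family of its own. Then $\Pr[\agr(\pi,a)>\delta r_0^2]=O(\delta^2)$.
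\end{lemma}

\begin{proof}
Partition each family as in Lemma~\ref{lemma:classes}(a). Except with probability $2r_0^4\beta=2\delta^2$, every piece in the test belongs to a class, and every two compatible pieces in the test have friendly classes.

Suppose that this holds and that more than $\delta r_0^2$ pieces are pairwise compatible. Rows with fewer than $K$ of these pieces account for at most $Kr_0$ of them. By Lemma~\ref{lemma:classes}(c,d), at least $\delta r_0^2/2$ of the pieces have decodable classes whose labels agree on the line $e$ of the test. So at least $\delta^2r_0^4/5$ ordered pairs of blocks from different rows decode to the same value at $e$.

Now fix $(i,j)$ and $(i',j')$ with $i\ne i'$. Given $e$, the two decoded values are independent. Form a random table by drawing, for each line $e$, a value from the conditional distribution of the second decoded value given $e$. Use an arbitrary value when decoding fails. By $(\ast)$, the first block decodes to the value of this table at $e$ with probability at most $13\delta_0$.

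The expected number of agreeing pairs is therefore at most $13\delta_0r_0^4$. Markov's inequality bounds the probability of the event above by $65\delta_0/\delta^2=65\delta^2$.
\end{proof}

\subsection{Subsampling and repetition}

A \emph{context} is a tuple $\kappa$ of $r_0^2-1$ pieces. Let $\chi_\kappa(a)=1$ if $a$ and $\kappa$ together contain more than $\delta r_0^2$ pairwise compatible pieces, and $\chi_\kappa(a)=0$ otherwise. Put $\epsilon=\delta^6$. By Hoeffding's inequality, every convex combination of the functions $\chi_\kappa$ is within $\epsilon$, uniformly on $X$, of an average of $t=O(\epsilon^{-2}\log|X|)$ of them.

For a type $p$, let $\calH_p$ consist of the following subsets of $X_p$:
\begin{itemize}
\item all superlevel sets of averages of $t$ functions $\chi_\kappa$;
\item all sets $A^\ell$, where $A$ consists of one literal at each position.
\end{itemize}
Then
$$\log|\calH_p|=O(tr_0^2\log|X|+k)=O(\delta^{-16}\log^2|X|+k)\le N^{0.993}.$$
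Apply Lemma~\ref{lemma:sampling} to the indicators of these sets, and obtain a list $U_p$ of $\lceil4Q|X_p|/k^\ell\rceil$ pieces. We treat its entries as distinct elements. Note that $Q\le|U_p|\le2^{N^{0.496}}$. Each set $R\in\calH_p$ satisfies
\begin{equation}\label{eq:sample}
2Q|R|/k^\ell-N\;\le\;|U_p\cap R|\;\le\;10Q|R|/k^\ell+N .
\end{equation}
From now on, block $(i,j,p)$ of the base system is a copy of $U_p$.

\myparagraph{Satisfiable case}
A satisfying assignment of $H$ gives a table without conflicts. This table gives values to all input variables, and these extend to the auxiliary variables so that all constraints hold. We obtain for each type a set $A_p$ of $k$ literals, one per position, with no clashes within or between these sets. By~\eqref{eq:sample}, $U_p$ has at least $2Q-N\ge Q$ entries in $A_p^\ell$. We take $Q$ of them as $\sigma_p$.

\myparagraph{Unsatisfiable case}
Let the blocks draw independent pieces, taking each entry with probability at most $2/Q$. We replace these distributions by uniform distributions on large families in $r_0^2$ rounds, one for each pair $(i,j)$.

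In round $(i,j)$, the probability of the event $\agr(\pi,a)>\delta r_0^2$ equals $\E_p\E_{a\sim\mu_p}\chi_p(a)$. Here $p$ is a uniformly random type, $\mu_p$ is the distribution of block $(i,j,p)$, and $\chi_p$ is a convex combination of functions $\chi_\kappa$ that does not depend on the distributions being replaced in this round.

Let $\hat\chi_p$ be an average of $t$ functions $\chi_\kappa$ that is within $\epsilon$ of $\chi_p$. Let $\mu'_p$ be uniform on a large family consisting of pieces of $X_p$ with the greatest values of $\hat\chi_p$. By~\eqref{eq:sample}, each superlevel set $R$ of $\hat\chi_p$ satisfies
$$\mu_p(R)\le\min\{1,\,20|R|/k^\ell\}+2/N\le\mu'_p(R)+2/N .$$
Integrate over the levels. It follows that replacing $\mu_p$ by $\mu'_p$ for all $p$ lowers the probability of the event by at most $2\epsilon+2/N$.

The total loss over all rounds is $O(\delta^2)$, and after the last round Lemma~\ref{lemma:large} applies. So the original distributions satisfy $\Pr[\agr(\pi,a)>\delta r_0^2]=O(\delta^2)$. In particular,
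\begin{equation}\label{eq:mean}
\E\,\agr(\pi,a)\le2\delta r_0^2 .
\end{equation}

\myparagraph{Repetition}
Take $\delta^{-3}$ copies of the base system, and let a test be the union of independent tests, one from each copy. Its size is $r=\delta^{-3}r_0^2=\delta^{-7}$. The value of $\agr$ is at most the sum of its values on the copies, which are independent. By~\eqref{eq:mean} and Hoeffding's inequality, in the unsatisfiable case it exceeds $3\delta r$ with probability at most $e^{-2/\delta}$.

This system has $\delta^{-7}w^5<\sqrt N$ blocks. Take enough disjoint copies of it to bring the number of blocks into $[\sqrt N,2\sqrt N]$, and sample the test in a uniformly random copy. Compatibility is always defined by clashes of literals, so properties (a) and (b) are preserved. There are at most $\sqrt N\,w^{5r_0\delta^{-3}}\le2^{N^{0.001}}$ tests. The slowest step is the construction of the lists $U_p$, which takes time $2^{O(N^{0.993})}$. This proves Theorem~\ref{th:system}.\hfill$\square$

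\appendix

\section{Proof of Lemma~\ref{lemma:sampling}}\label{sec:sampling}

After choosing $x_1,\ldots,x_j$, consider the potential
$$\sum_{h\in\calH}\left(\prod_{i\le j}\frac{1+h(x_i)}{1+\mu_h}+\prod_{i\le j}\frac{1-h(x_i)/2}{1-\mu_h/2}\right).$$
It starts at $2|\calH|=2^B$, and a uniformly random next element preserves it in expectation. So we can choose the elements one at a time without increasing it.

For $x\in[0,1]$ we have $2^x\le1+x\le2^{2x}$ and $2^{-x}\le1-x/2\le2^{-x/2}$. At the end, each $h$ therefore satisfies
$$2^{\sum_ih(x_i)}\le2^{B+2t\mu_h}\qquad\text{and}\qquad2^{-\sum_ih(x_i)}\le2^{B-t\mu_h/2},$$
which is the claim.\hfill$\square$

\end{document}
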